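\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Regularity of foliations and entropy rigidity]{Regularity of foliations and entropy rigidity of Anosov diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Near an irreducible hyperbolic automorphism of a torus of any dimension, we classify the smooth diffeomorphisms whose invariant volume has maximal entropy. Up to smooth conjugacy, they are the perturbations along the stable leaves and those along the unstable leaves. If such a diffeomorphism is symplectic, it is smoothly conjugate to the automorphism. Analogous statements hold when the entropy is replaced by the sum of the Lyapunov exponents above any spectral gap. The main tool is an extension of Journ\'e's lemma to nested invariant subbundles.
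\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the regularity that a single Lyapunov quantity can impose on the invariant foliations of an Anosov diffeomorphism. Micena and Tahzibi \cite{MT} proved that the strong unstable exponent of a conservative, absolutely partially hyperbolic diffeomorphism of $\T^3$ never exceeds that of its linearization, and that equality holds when the foliation has uniformly bounded densities. They conjectured that bounded densities characterize linear maps up to $C^1$ conjugacy, and they asked which maps maximize the exponent.

On $\T^2$, a conservative Anosov map which maximizes the exponent is smoothly conjugate to a linear one \cite{dlL}. In higher dimension there is a well known obstruction. One can perturb an automorphism along the leaves of a linear foliation of dimension at least two, preserving volume. This changes individual exponents but not their sum along the leaves \cite{BB,BKR}. We prove that, near an irreducible automorphism, this is the only obstruction. It disappears for symplectic maps, and so for them one number detects the smooth conjugacy class of the automorphism.

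Throughout, smooth means $C^\infty$, and $f$ is a smooth transitive Anosov diffeomorphism of a closed connected manifold $M$ of dimension $d$. We fix a metric and $\tau<1$ with $\|Df|E^s\|\le\tau$ and $\|Df^{-1}|E^u\|\le\tau$. For an invariant subbundle $E$ we put $J^E=|\det Df|E|$, and $J^u=J^{E^u}$. Two functions are \emph{cohomologous} if their difference is $\psi\circ f-\psi$ with $\psi$ continuous. We call $f$ \emph{conservative} if it preserves a smooth volume $m$. In that case $\lambda_1(f)\ge\dots\ge\lambda_d(f)$ are the Lyapunov exponents of $m$, and
$$\Lambda_k(f)=\lambda_1(f)+\dots+\lambda_k(f).$$

\subsection{Regularity of foliations}
The foliations $\F^s$ and $\F^u$ have smooth leaves, but in general they are only H\"older continuous. Many invariant objects are smooth along one of them and not along the other.

\begin{definition}
A continuous function, section or subbundle is \emph{$s$-smooth} if its derivatives of each order along stable leaves exist and are bounded on $M$. We define \emph{$u$-smooth} in the same way.
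\end{definition}

The conditional measures of the SRB measure on unstable leaves have densities. The ratio of the densities at two points of a leaf is
$$\Delta^u(x,y)=\prod_{i\ge1}\frac{J^u(f^{-i}x)}{J^u(f^{-i}y)}.$$
The next condition was introduced in \cite{MT} for one-dimensional foliations. We state it in the form in which it is used there.

\begin{definition}
$\F^u$ has the \emph{uniform bounded density} (U.B.D.) property if $\Delta^u(x,y)$ is bounded over all $x\in M$ and all $y\in\F^u(x)$.
\end{definition}

This property concerns only a determinant, and when $\dim E^u>1$ it gives no direct control of individual directions. The difficulty is to extract a smooth foliation from it.

\section{Statement of Results and Questions}

Let $L$ be a hyperbolic automorphism of $\T^d$ whose characteristic polynomial is irreducible over $\mathbb Q$. We call $k$ a \emph{gap} if $\lambda_k(L)>\lambda_{k+1}(L)$. A gap gives an invariant splitting $\R^d=E_k(L)\oplus F_k(L)$, where $E_k(L)$ carries the $k$ largest exponents. For $f$ near $L$ it continues to a dominated splitting $E_k(f)\oplus F_k(f)$. The index $k=\dim E^u$ is always a gap, and for this index $\Lambda_k(f)=h_m(f)$ and $\Lambda_k(L)=h_{\rm top}(f)$.

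Given an $L$-invariant subspace $P_0\subset\R^d$, we say that $f$ is \emph{of type $P_0$} if it is smoothly conjugate to a map
$$z\mapsto Lz+X(z),\qquad X:\T^d\to P_0\ \text{smooth}.$$

\begin{theorem}\label{main}
There is a $C^\infty$ neighborhood $\U$ of $L$ such that, for every conservative $f\in\U$ and every gap $k$, we have $\Lambda_k(f)\le\Lambda_k(L)$, and the following are equivalent:
\begin{enumerate}
\item $\Lambda_k(f)=\Lambda_k(L)$;
\item $\log J^{E_k(f)}$ is cohomologous to a smooth function;
\item $f$ is of type $E_k(L)$ or of type $F_k(L)$;
\item $\lambda_i(f)=\lambda_i(L)$ for all $i>k$, or $\lambda_i(f)=\lambda_i(L)$ for all $i\le k$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{corubd}
For conservative $f\in\U$, the following are equivalent: $\F^u$ has the U.B.D. property; $h_m(f)=h_{\rm top}(f)$; $f$ is of type $E^u(L)$ or $E^s(L)$. In this case one of $\F^s,\F^u$ is smoothly conjugate to a linear foliation.
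\end{corollary}

\begin{theorem}[Entropy rigidity]\label{symp}
Suppose that $f\in\U$ preserves a smooth symplectic form. If $h_m(f)=h_{\rm top}(f)$, or more generally if $\Lambda_k(f)=\Lambda_k(L)$ for one gap $k$, then $f$ is smoothly conjugate to $L$.
\end{theorem}

The closest earlier results are those of Saghin--Yang \cite{SY} and Gogolev--Kalinin--Sadovskaya \cite{GKS}, with the regularity improved in \cite{KSW}. They obtain smooth conjugacy when \emph{all} the exponents agree with those of $L$, under conditions on the spectrum. Their neighborhood is a $C^1$ neighborhood, so it is larger than ours. The recent rigidity theorems \cite{W}, and \cite{GR} in the symplectic case, assume matching periodic data. From a single equality one was able to derive a cohomological equation for the Jacobian; see \cite{SY}, and \cite{BSYY,MMRU} for related results. That equation is our starting point.

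Theorem \ref{symp} is a counterpart for diffeomorphisms of Katok's entropy conjecture for geodesic flows. Local cases of that conjecture are due to Flaminio \cite{Fl} and Humbert \cite{Hu}, and a proof of the full conjecture is given in the preprint \cite{O}. The latter starts, as Section \ref{secflag} does, from two transported volume forms with opposite leafwise regularity. It then studies polynomial relations among jets of plaques, and excludes a degenerate alternative by using the boundary at infinity. We do not use its results.

\begin{remark}
If $\dim E_k(L)\ge2$, compose $L$ with a small conservative diffeomorphism which moves points along $E_k(L)$ and changes the eigenvalues at the fixed point $0$. This shows that (3) cannot be improved to conjugacy with $L$.

Irreducibility cannot be dropped from Theorem \ref{symp}. For a hyperbolic $A\in SL(2,\mathbb Z)$ and a small function $\varphi$ on $\T^2$, the symplectic map $(x,y)\mapsto(Ax,A^{-T}(y+\nabla\varphi(x)))$ has the same exponents as its linear part. If $0$ is a critical point of $\varphi$ whose Hessian pairs the two eigenlines of $A$ nontrivially, the derivative at $0$ has a Jordan block, and there is no $C^1$ conjugacy.
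\end{remark}

\begin{remark}
Bochi, Katok and Rodriguez Hertz \cite{BKR} note that their construction of prescribed spectra meets difficulties on the faces $\Lambda_k(f)=\Lambda_k(L)$ with $1<k<d-1$. Item (4) shows that in $\U$ there is an actual obstruction on these faces.
\end{remark}

The smooth foliation in Corollary \ref{corubd} comes from two results which are valid on any manifold. By a \emph{cocycle} we mean a smooth automorphism $A$, covering $f$, of a smooth real vector bundle $\E$.

\begin{definition}\label{defbunch}
The cocycle $A$ is \emph{$q$-bunched by blocks} if $\E$ is a direct sum of invariant $\beta$-H\"older subbundles $\E_i$ such that
$$\|A^n|\E_i(x)\|\,\|(A^n|\E_i(x))^{-1}\|\le Ce^{\varepsilon n}\quad(n\ge0),\qquad\text{where } e^{q\varepsilon}\tau^\beta<1.$$
We say that $f$ is \emph{bunched by blocks} if $Df$ has this property for $q=d2^d$.
\end{definition}

Nothing is required of the relative rates of different blocks. The condition holds for every $f$ with a dominated splitting into lines, and for every smooth $f$ which is $C^1$ close to $L$.

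\begin{theorem}\label{flag}
Let $f$ be bunched by blocks and let $TM=E\oplus F$ be a dominated splitting, with $E$ dominating $F$. Then $\log J^E$ is cohomologous to a smooth function if and only if there are smooth invariant subbundles
$$0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_l=TM$$
such that, for each $i$, either $V_i\subset V_{i-1}+E$ or $V_i\subset V_{i-1}+F$.
\end{theorem}

\begin{corollary}\label{corfol}
If $f$ is bunched by blocks and $\F^u$ has the U.B.D. property, then $f$ preserves a smooth foliation of positive dimension which subfoliates $\F^s$ or $\F^u$.
\end{corollary}

\begin{theorem}\label{sandwich}
Let $A$ be a cocycle of rank $N$ which is $N$-bunched by blocks. Let $V\subset Z$ be invariant subbundles, one of them $s$-smooth and the other $u$-smooth. Then there is a smooth invariant subbundle $R$ with $V\subset R\subset Z$.
\end{theorem}

For $V=Z$ this is Journ\'e's lemma \cite{J}. Our rigidity theorems are local, and we leave the following questions open.

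\begin{question}
Does the entropy statement of Theorem \ref{symp} hold for every symplectic Anosov diffeomorphism homotopic to $L$, or at least in a $C^1$ neighborhood of $L$?
\end{question}

\begin{question}
Does Theorem \ref{flag} hold without bunching, with the subbundles defined on an open dense set?
\end{question}

\section{Preliminaries}

We collect here the standard facts that we use, together with some first consequences.

\subsection{Cocycles over Anosov diffeomorphisms}
Let $\F^s_r(x)$ be the closed ball of radius $r$ in the stable leaf of $x$, and fix a small $\delta\le1$. The plaques $\F^s_\delta(x)$ depend continuously on $x$ in the $C^\infty$ topology. Along them, every derivative of positive order of $f^n$ is $O(\tau^n)$. We write $\|\cdot\|_l$ for the $C^l$ norm of a section over a plaque. A \emph{piece} is a nonempty open subset of a stable leaf. Unstable leaves are dense, so every piece contains a point with dense backward orbit. We also use the following facts and their unstable versions.

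\begin{itemize}
\item[(P1)] A function or subbundle which is $s$-smooth and $u$-smooth is smooth \cite{J}.
\item[(P2)] If $TM=E\oplus F$ and $E$ dominates $F$, then $E$ is $u$-smooth and $F$ is $s$-smooth. This is the $C^r$ section theorem \cite{HPS} applied along the leaves.
\item[(P3)] If $\psi$ is continuous and $g=\psi\circ f-\psi$ is $s$-smooth, then $\psi$ is $s$-smooth. Indeed, $\psi(y)-\psi(x)=\sum_{n\ge0}(g(f^nx)-g(f^ny))$ on stable plaques.
\item[(P4)] A cocycle $A$ which is $1$-bunched by blocks has \emph{holonomies}. These are isomorphisms $H_{x,y}:\E(x)\to\E(y)$, for $y\in\F^s_\delta(x)$, which are continuous in $(x,y)$, preserve the blocks, and satisfy
$$A(y)H_{x,y}=H_{fx,fy}A(x),\qquad\|H_{x,y}-\mathrm{Id}\|\le C\,d(x,y)^\beta$$
in smooth local trivializations. On each block, $H_{x,y}=\lim A^n(y)^{-1}A^n(x)$, with nearby fibers identified, and the convergence is geometric \cite{KS,S}.
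\end{itemize}

If $A$ is $q$-bunched by blocks, then $\ext^jA$ is $(q/j)$-bunched by blocks. Its blocks are the bundles $\bigotimes_i\ext^{a_i}\E_i$, and we take $\ext^jH$ as its holonomies.

The first lemma is essentially contained in \cite{MT}.

\begin{lemma}\label{ubd}
$\F^u$ has the U.B.D. property if and only if $\log J^u$ is cohomologous to a constant.
\end{lemma}

\begin{proof}
If $\log J^u=c+\psi\circ f-\psi$, then $\Delta^u(x,y)=e^{\psi(x)-\psi(y)}$. Conversely, suppose that $\Delta^u$ is bounded. Then
$$\prod_{i=0}^{n-1}\frac{J^u(f^ix)}{J^u(f^iy)}=\frac{\Delta^u(f^nx,f^ny)}{\Delta^u(x,y)}$$
is bounded for $y\in\F^u(x)$. By density, the left side is bounded for all $x,y$ and $n$. So all periodic averages of $\log J^u$ agree, and Liv\v sic's theorem applies.
\end{proof}

\begin{lemma}\label{compare}
Let $B$ be $1$-bunched by blocks, with holonomies $H$, and let $\Xi$ be a nowhere zero $C^1$ section over a piece. Then the piece contains a point $x$ with dense backward orbit such that, for $x_n=f^{-n}x$ and $\Xi_n(y)=B^n(y)^{-1}\Xi(f^ny)$,
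$$\sup_{y\in\F^s_\delta(x_n)}|\Xi_n(y)-H_{x_n,y}\Xi_n(x_n)|=o\big(|\Xi_n(x_n)|\big).$$
\end{lemma}

\begin{proof}
Shrink the piece until each block component $\Xi^i$ vanishes either identically or nowhere, and choose $x$ in it. For a nonvanishing component,
$$\Xi^i_n(y)-H_{x_n,y}\Xi^i_n(x_n)=B^n(y)^{-1}\big[\Xi^i(f^ny)-H_{x,f^ny}\Xi^i(x)\big].$$
The bracket lies in the $i$-th block and has norm at most $C\tau^{\beta n}|\Xi^i(f^ny)|$. Hence the left side has norm at most $C(e^\varepsilon\tau^\beta)^n|\Xi^i_n(y)|$. Summing over $i$ gives an error $o(|\Xi_n(y)|)$, and the statement follows.
\end{proof}

\begin{corollary}\label{holinv}
If $A$ has rank $N$ and is $N$-bunched by blocks, then every smooth invariant subbundle $R$ is invariant under stable and unstable holonomies.
\end{corollary}

\begin{proof}
Let $\rho$ be the rank of $R$, and apply Lemma \ref{compare} to a local section $\Xi$ of $\ext^\rho R$. Each $\Xi_n$ spans $\ext^\rho R$. Letting $x_n$ tend to a given point $z$, we get $R(y)=H_{z,y}R(z)$. For unstable holonomies use $f^{-1}$.
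\end{proof}

\subsection{Perturbations of toral automorphisms}\label{pretorus}
The eigenvalues of $L$ are simple. Split $\R^d$ according to their moduli, and choose an inner product for which the summands are orthogonal and $L$ is conformal on each. For smooth $f$ which is $C^1$ close to $L$, this splitting continues to a dominated one. It is H\"older, with an exponent depending only on $L$ and with constants that are uniform on $C^2$ bounded sets. Hence $f$ is bunched by blocks.

As $f\to L$ in $C^2$, the holonomies of $Df$ tend uniformly to the identity. Indeed, the convergence in (P4) is uniform in $f$, and each term tends to the identity.

Let $P_0\ne0$ be an $L$-invariant subspace, and view $\nu\in\mathbb Z^d$ as a linear form. Then
\begin{equation}\label{liouville}
\|\nu|_{P_0}\|\ge c|\nu|^{1-d}\qquad(\nu\ne0).
\end{equation}
To see this, take an eigenvector $e\in P_0\otimes\mathbb C$ whose entries are algebraic integers in the field of its eigenvalue. By irreducibility $\nu(e)\ne0$, so the product of its $d$ conjugates is a nonzero integer.

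It follows that $P_0$ is dense in $\T^d$. By the Borel--Cantelli lemma, almost every $\alpha\in P_0$ is \emph{Diophantine}, that is, $|\nu(\alpha)|\ge c|\nu|^{-b}$ for some $b,c>0$ and all $\nu\neq0$.

\begin{theorem}[Arnold, Moser \cite{Mo}]\label{kam}
Let $\alpha$ be Diophantine. Every smooth vector field $Y$ on $\T^d$ in a $C^\infty$ neighborhood of $\alpha$ can be written as $Y=\Phi_*\alpha+c$, where $\Phi$ is a smooth diffeomorphism and $c\in\R^d$. The pair $(\Phi,c)$ depends continuously on $Y$ in the $C^\infty$ topology, and equals $(\mathrm{id},0)$ for $Y=\alpha$.
\end{theorem}

In this form the statement is the inverse function theorem of \cite{Ha}, applied to $(\Phi,c)\mapsto\Phi_*\alpha+c$ with the normalization $\Phi(0)=0$.

\section{Technical Regularity Results and proof of Theorem \ref{sandwich}}\label{secsand}

In this section $A$ has rank $N$ and is $N$-bunched by blocks, and $Z$ is a continuous invariant subbundle. Let $\rho_s(Z)$ be the largest integer $\rho$ such that, for every $l$, the bundle $Z$ contains a $C^l$ subbundle of rank $\rho$ over some piece. Define $\rho_u(Z)$ in the same way with unstable leaves.

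We need two propositions. The first turns regularity over one piece into uniform regularity. The second says that smooth sections which lie approximately in $Z$ cannot have larger rank than exact ones.

\begin{proposition}\label{core}
$Z$ contains an invariant $s$-smooth subbundle $Z^s$ of rank $\rho_s(Z)$. Every smooth section of $Z$ over a piece takes values in $Z^s$.
\end{proposition}

\begin{proposition}\label{approx}
There is $\kappa>0$, depending only on $A$ and $\tau$, with the following property. Let $a\ge0$. Suppose that, for a sequence $r\to0$, there are points $x$ and smooth sections $\xi^1,\dots,\xi^\rho$ of $\E$ over $\F^s_r(x)$ with
$$|D^l\xi^i|\le C_lr^{-l}\ \ (l\ge0),\quad\dist(\xi^i,Z)\le Cr^{a+\kappa},\quad|\xi^1\wedge\dots\wedge\xi^\rho(x)|\ge cr^a,$$
where $C_l,C,c>0$ do not depend on $r$. Then $\rho\le\rho_s(Z)$.
\end{proposition}

The essential point is that $\kappa$ does not depend on the constants $C_l$. We choose it so that the proposition holds for $f^{-1}$ too.

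\subsection{Proof of Theorem \ref{sandwich}}
Replacing $f$ by $f^{-1}$ if necessary, we may suppose that $V$ is $s$-smooth and $Z$ is $u$-smooth. Then $R=Z^s$ contains $V$. We shall prove that $R$ is smooth. Let $\rho$ be its rank, which we may assume positive. It is enough to show that $\rho_u(R)\ge\rho$: then $R$ is $u$-smooth by Proposition \ref{core} for $f^{-1}$, and (P1) applies.

As in Journ\'e's proof, we interpolate on a grid of leaves. The interpolating section is obtained by counting parameters, as in Pad\'e approximation.

Let $\theta\le1/2$ be a H\"older exponent of $E^s$ and $E^u$, and let $d_s,d_u$ be their dimensions. Fix an integer $K$ with $\theta K\ge2\kappa$, and then an integer $D$ so large that
\begin{equation}\label{count}
ND^d-(N-\rho)(D+K)^d>(\rho-1)D^d.
\end{equation}
Fix a set $G\subset[-1,1]$ of $D+K$ points. Let $\mathcal P$ be the space of polynomial maps $\R^d\to\R^N$ of degree less than $D$ in each variable, with a Euclidean norm. Constants below may depend on these choices, but not on $r$.

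Take a chart centered at some point, in which $E^u$ and $E^s$ at that point are the coordinate planes, and trivialize $\E$ there. For small $r$, let $(X,Y)\in\R^{d_u}\times\R^{d_s}$ be the coordinates divided by $r$. We regard elements of $\mathcal P$ as sections in these coordinates. Every unstable plaque which meets $[-2,2]^d$ contains the graph of a map $U:[-5,5]^{d_u}\to\R^{d_s}$ with
\begin{equation}\label{graphs}
|D^jU|\le C_jr^{\theta j}\qquad(j\ge1).
\end{equation}
For $j=1$ this is H\"older continuity of $E^u$. For $j\ge2$ it holds because $r^{j-1}\le r^{\theta j}$. Stable plaques have the same description.

\begin{lemma}\label{spread}
Let $\xi\in\mathcal P$ have norm one, and let $W$ be a fixed $u$-smooth subbundle. Suppose that, for each $a\in G^{d_u}$, an unstable graph has a point with $X=a+O(r^\theta)$ at which $\dist(\xi,W)=O(r^{\theta K})$. Then $\dist(\xi,W)=O(r^{\theta K})$ on the whole graph. The same holds for stable graphs and $s$-smooth subbundles.
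\end{lemma}

\begin{proof}
Let $\Pi(X)$ be the orthogonal projection onto $W^\perp$ at $(X,U(X))$, so that $|D^j\Pi|\le C_jr^j$. Put $g(X)=\Pi(X)\xi(X,U(X))$. In $\partial_{X_i}^{D+K}g$, at most $D-1$ derivatives can fall on the explicit variable $X_i$ of $\xi$. Each of the others falls on $U$ or on $\Pi$ and contributes a factor $O(r^\theta)$, by \eqref{graphs}. Hence $\partial_{X_i}^{D+K}g=O(r^{\theta K})$ for every $i$. Lemma \ref{interp} of the appendix gives the conclusion.
\end{proof}

For $a\in G^{d_u}$ and $b\in G^{d_s}$, let $S_a$ be the stable graph through $(a,0)$ and $U_b$ the unstable graph through $(0,b)$. They meet at a point $z_{ab}=(a,b)+O(r^\theta)$. Define
$$\mathcal S_r=\{\xi\in\mathcal P:\ \xi(z_{ab})\in R(z_{ab})\text{ for all }a,b\}.$$
By \eqref{count}, $\dim\mathcal S_r>(\rho-1)D^d$.

Let $\xi\in\mathcal S_r$ have norm one. Since $R$ is $s$-smooth, Lemma \ref{spread} gives $\dist(\xi,R)=O(r^{\theta K})$ on every $S_a$. Each unstable graph crosses all the $S_a$, and $R\subset Z$. Since $Z$ is $u$-smooth, a second application of the lemma gives
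\begin{equation}\label{nearZ}
\dist(\xi,Z)=O(r^{2\kappa})\quad\text{on }[-2,2]^d.
\end{equation}

We claim that, for all small $r$ and all such $\xi$,
\begin{equation}\label{nearR}
\dist(\xi,R)\le r^\kappa\quad\text{on }[-1,1]^d.
\end{equation}
Suppose that this fails at points $z$, for a sequence $r\to0$. On a stable ball about $z$, of radius a small multiple of $r$, add to $\xi$ a frame of $R$ which has bounded derivatives and is orthonormal at $z$. By \eqref{nearZ}, these $\rho+1$ sections satisfy the hypotheses of Proposition \ref{approx} with $a=\kappa$. This contradicts $\rho=\rho_s(Z)$, and proves the claim.

Finally, by Lemma \ref{rank} of the appendix, there are unit vectors $\xi^1,\dots,\xi^\rho\in\mathcal S_r$ and a point $z\in[-\frac12,\frac12]^d$ with $|\xi^1\wedge\dots\wedge\xi^\rho(z)|\ge c$, where $c>0$ is independent of $r$. Restrict these sections to an unstable ball about $z$, of radius a small multiple of $r$. By \eqref{nearR}, Proposition \ref{approx} applies to $f^{-1}$ and the bundle $R$, with $a=0$. It gives $\rho\le\rho_u(R)$. \qed

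\subsection{An estimate for pull-backs}
Fix $C_0>1$ larger than the norms of all exterior powers of $A$ and $A^{-1}$. Let $B=\ext^\rho A$. The operator $(T\Xi)(y)=B(y)^{-1}\Xi(fy)$ takes sections over $\F^s_\delta(fx)$ to sections over $\F^s_\delta(x)$.

The matrix $B^n(y)^{-1}$ is a product of $n$ factors with uniformly bounded derivatives along stable plaques. Differentiating it costs only a power of $n$, so
\begin{equation}\label{crude}
\|T^n\Xi\|_l\le C_lC_0^n\|\Xi\circ f^n\|_l.
\end{equation}
By the chain rule, $\|\Xi\circ f^n\|_l\le C_l\tau^{ln}\|\Xi\|_l+C_l\|\Xi\|_{l-1}$. Take $n$ large, and then interpolate $\|\Xi\|_{l-1}$ between $\|\Xi\|_0$ and $\|\Xi\|_l$. We obtain an inequality of Doeblin--Fortet type: whenever $C_0\tau^l<\gamma<1$, there are an integer $p\ge1$ and a constant $C'$ with
\begin{equation}\label{DF}
\|T^p\Xi\|_l\le\gamma^p\|\Xi\|_l+C'\|\Xi\|_0.
\end{equation}

\subsection{Proof of Proposition \ref{core}}
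Put $\rho=\rho_s(Z)$, and choose $l_0$ such that $Z$ has no $C^{l_0}$ subbundle of rank $\rho+1$ over any piece. Then:

\smallskip
$(*)$ \emph{A $C^{l_0}$ subbundle of $Z$ of rank $\rho$ over a piece contains every $C^{l_0}$ section of $Z$ over that piece. In particular it is unique.}
\smallskip

This settles the case $\rho=0$, so let $\rho\ge1$. Put $\gamma=1/(2C_0)$ and take any $l>l_0$ with $C_0\tau^l<\gamma$. Over some piece there is a nowhere zero, decomposable $C^l$ section $\Xi$ of $\ext^\rho Z$. Take $x$ and $\Xi_n=T^n\Xi$ as in Lemma \ref{compare}, and put $a_n=|\Xi_n(x_n)|$.

By that lemma, for large $n$ the norm $|\Xi_n|$ is comparable to $a_n$ on the whole plaque $\F^s_\delta(x_n)$. Moreover $a_{n+p}\ge C_0^{-p}a_n$. So \eqref{DF} gives
$$\frac{\|\Xi_{n+p}\|_l}{a_{n+p}}\le2^{-p}\,\frac{\|\Xi_n\|_l}{a_n}+C.$$
Thus the sections $\Xi_n/a_n$ are bounded in $C^l$ and bounded away from zero.

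Every $z\in M$ is a limit of a subsequence of $x_n$. By the Arzel\`a--Ascoli theorem, $Z$ contains a $C^{l-1}$ subbundle of rank $\rho$ over $\F^s_\delta(z)$, with bounds independent of $z$. By $(*)$, these subbundles agree on overlaps, do not depend on $l$, and are carried to one another by $A$. They define $Z^s$. If $z_j\to z$, every $C^{l_0}$ limit of the subbundles $Z^s|\F^s_\delta(z_j)$ equals $Z^s|\F^s_\delta(z)$, again by $(*)$. Hence $Z^s$ is continuous, and so it is $s$-smooth. The last assertion is $(*)$. \qed

\subsection{Proof of Proposition \ref{approx}}
Choose $\kappa$ with $C_0^4\tau^\kappa<1$. Put $\Xi=\xi^1\wedge\dots\wedge\xi^\rho$, and let $n$ be the least integer with $\tau^n\le r$. For $j\ge n$ the section $\Xi_j=T^j\Xi$ is defined on $\F^s_\delta(f^{-j}x)$. The derivatives of $f^n$ along plaques are $O(r)$, so $\|\Xi\circ f^n\|_l$ is bounded independently of $r$. By \eqref{crude},
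\begin{equation}\label{upper}
\|\Xi_n\|_l\le C_lC_0^n.
\end{equation}
Evaluating at the center of the plaque, we also have
\begin{equation}\label{lower}
\|\Xi_j\|_0\ge c\,(\tau^aC_0^{-2})^n\qquad(n\le j\le2n).
\end{equation}

Choose $\gamma>0$ with $2\gamma C_0<\tau^aC_0^{-2}$. Take any $l$ with $C_0\tau^l<\gamma$, and take $p,C'$ from \eqref{DF}. Suppose that $C'\|\Xi_j\|_0\le\gamma^p\|\Xi_j\|_l$ for all $j\in[n,2n]$. Then $\|\Xi_{j+p}\|_l\le(2\gamma)^p\|\Xi_j\|_l$ for these $j$. With \eqref{upper}, this gives $\|\Xi_j\|_l\le C(2\gamma C_0)^n$ for some $j\in(2n-p,2n]$, which contradicts \eqref{lower} when $n$ is large.

Hence, for small $r$, there is $j\in[n,2n]$ such that $\Xi_j/\|\Xi_j\|_0$ has $C^l$ norm at most $C'\gamma^{-p}$. Since $Z$ is invariant, the distance from this section to $\ext^\rho Z$ is at most
$$C\,C_0^{2n}\,r^{a+\kappa}\,(\tau^aC_0^{-2})^{-n}\le C(C_0^4\tau^\kappa)^n,$$
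which tends to $0$. A subsequence converges to a nonzero, pointwise decomposable $C^{l-1}$ section of $\ext^\rho Z$ over a plaque. Where it does not vanish, it defines a $C^{l-1}$ subbundle of $Z$ of rank $\rho$. As $l$ is arbitrarily large, $\rho\le\rho_s(Z)$. \qed

\section{Smooth Jacobians and Smooth Flags}\label{secflag}

\subsection{Proof of Theorem \ref{flag}}
Let $\pi$ be the projection onto $E$ along $F$, and put $k=\dim E$. At a periodic point, $\pi$ is a spectral projection of the derivative of the return map. Periodic points are dense, so $\pi$ preserves every continuous invariant subbundle. On the quotient of two nested ones, it induces a continuous projection, whose rank is constant.

Suppose that the flag exists. Then $\ext^kE$ is continuously and equivariantly isomorphic to the tensor product of the determinant lines of those $V_i/V_{i-1}$ on which $\pi$ is the identity. This product is a smooth line bundle, so $\log J^E$ is cohomologous to a smooth function.

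Conversely, let $\log J^E=\varphi+\psi\circ f-\psi$, with $\varphi$ smooth and $\psi$ continuous. We first find a smooth line inside a quotient of $\ext^kTM$, and then pass from it to subbundles of $TM$.

\smallskip
\emph{Step 1.} Let $\ell$ be the orientation line bundle of $E$. Its transition functions are $\pm1$, so it is a smooth bundle on which $Df$ acts isometrically. We multiply this action by $e^\varphi$. Let $\iota:\ext^kE\to\ell$ be $e^{-\psi}$ times the canonical isometry. It is equivariant, and it is $u$-smooth by (P2) and (P3).

The equivariant map $w=\iota\circ\ext^k\pi:\ext^kTM\to\ell$ factors through the $s$-smooth line bundle $\ext^k(TM/F)$. Write the norm of the induced isomorphism as $e^{-\psi'}$. Then $\psi'$ is continuous, and the logarithm of the Jacobian of $Df$ on $TM/F$ equals $\varphi+\psi'\circ f-\psi'$. By (P3), $\psi'$ is $s$-smooth, and hence so is $w$.

In the bundle $\ext^kTM\oplus\ell$, the graph of $\iota$ is $u$-smooth and lies in the graph of $w$, which is $s$-smooth. This bundle has rank at most $2^d$, and its cocycle is $2^d$-bunched by blocks. By Theorem \ref{sandwich}, there is a smooth invariant subbundle between the two graphs. It is the graph of $w$ over a smooth invariant subbundle $P\subset\ext^kTM$ which contains $\ext^kE$, and $w|P$ is smooth. Therefore $P'=\ker(w|P)$ is smooth and invariant, and
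\begin{equation}\label{line}
P/P'\cong\ext^kE.
\end{equation}

\smallskip
\emph{Step 2.} Fix a periodic point $x_0$. Let $\mathbf G\subset GL(T_{x_0}M)$ be the stabilizer of the pair $(P(x_0),P'(x_0))$. It contains the derivative $g_0$ of the return map.

By Corollary \ref{holinv}, $P$ and $P'$ are invariant under $\ext^kH$, where $H$ is any stable or unstable holonomy of $Df$. Every $x\in M$ is joined to $x_0$ by a chain of stable and unstable plaques. Hence some isomorphism $T_{x_0}M\to T_xM$ carries the pair at $x_0$ to the pair at $x$. In a local trivialization, $x\mapsto(P(x),P'(x))$ is thus a smooth map into a single orbit of an algebraic action of $GL(d,\R)$. Such an orbit is an embedded submanifold. So the isomorphisms above form a smooth $Df$-invariant principal $\mathbf G$-bundle over $M$. Consequently, every $\mathbf G$-invariant subspace of $T_{x_0}M$ is the fiber of a smooth invariant subbundle.

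\smallskip
\emph{Step 3.} Take a composition series of the $\mathbf G$-module $T_{x_0}M$, and let $V_0\subsetneq\dots\subsetneq V_l$ be the corresponding smooth subbundles. Put $Q_i=V_i(x_0)/V_{i-1}(x_0)$ and $Q=\bigoplus Q_i$.

By a theorem of Chevalley \cite{C}, tensor products of finite-dimensional semisimple representations of any group are semisimple in characteristic zero. So $\ext^kQ$ is semisimple. It has the same composition factors as $\ext^kT_{x_0}M$, and therefore contains a $\mathbf G$-invariant line isomorphic to $P(x_0)/P'(x_0)$. By \eqref{line}, $g_0$ acts on this line by $\det(g_0|E(x_0))$.

Let $Q^+\subset Q$ be the spectral subspace of $g_0$ for its $k$ eigenvalues of largest modulus. By domination, $\det(g_0|E(x_0))$ is a simple eigenvalue on $\ext^kQ$, with eigenline $\ext^kQ^+$. Thus $\ext^kQ^+$ is $\mathbf G$-invariant, and so is $Q^+=\bigoplus(Q^+\cap Q_i)$. Each $Q_i$ is simple, so $Q^+\cap Q_i$ is $0$ or $Q_i$. This says that $\pi$ induces $0$ or the identity on $V_i/V_{i-1}$ at $x_0$, and hence everywhere. \qed

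\subsection{Proof of Corollary \ref{corfol}}
By Lemma \ref{ubd} and Theorem \ref{flag}, one of $E^s,E^u$ contains a nonzero smooth invariant subbundle. Suppose that it is $Z=E^u$. Then $Z^s\neq0$, and we proved in Section \ref{secsand} that $Z^s$ is smooth. The bracket of two smooth sections of $Z^s$ is smooth and tangent to $\F^u$, so it lies in $Z^s$ by Proposition \ref{core}. Hence $Z^s$ is integrable. \qed

\section{Smooth Distributions near a Linear Map}

We now return to the torus. In the following proposition, $f$ need not be conservative and $P$ is not assumed to be integrable.

\begin{proposition}\label{linear}
There is a $C^\infty$ neighborhood $\U$ of $L$ with the following property. If $f\in\U$ has a smooth invariant subbundle $P$ with $0<\dim P<d$, then $f$ is of type $P_0$ for an $L$-invariant subspace $P_0$ of the same dimension. If $P$ lies in $E_k(f)$, or in $F_k(f)$, then $P_0$ lies in $E_k(L)$, or in $F_k(L)$, respectively.
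\end{proposition}

\begin{proof}
It suffices to take a sequence of pairs $(f,P)$ with $f\to L$ in $C^\infty$, and to prove the conclusion along a subsequence. We omit the index, and $o(\cdot)$ refers to this sequence. We may assume that $\dim P$ is constant and that the same inclusions hold for all terms.

\smallskip
\emph{Step 1: uniform convergence.} Along a subsequence, the fiber of $P$ at the fixed point of $f$ near $0$ converges to an $L$-invariant subspace $P_0$. This subspace satisfies the required inclusions. Every point is joined to the fixed point by a bounded number of plaques, and the holonomies tend to the identity. By Corollary \ref{holinv}, $P\to P_0$ uniformly.

Let $Q_0$ be the $L$-invariant complement of $P_0$, and let $L_P,L_Q$ be the two restrictions of $L$. Then $P$ is the graph of a smooth map $\sigma:\T^d\to\mathrm{Hom}(P_0,Q_0)$, and $\sigma\to0$ uniformly. In terms of the blocks of $Df$, invariance reads
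\begin{equation}\label{inv}
f_{QP}+f_{QQ}\,\sigma=(\sigma\circ f)(f_{PP}+f_{PQ}\,\sigma).
\end{equation}

\smallskip
\emph{Step 2: smooth convergence.} For a smooth vector valued function $v$ on $\T^d$, let $\bar v$ be its mean for Haar measure, and put
$$|v|_l^2=\int|D^lv|^2=\sum_\nu|2\pi\nu|^{2l}|\hat v(\nu)|^2.$$
Fix $n$ with $\max(|\nu\circ L^n|,|\nu\circ L^{-n}|)\ge2|\nu|$ for all $\nu$. Then $2^l|v|_l\le|v\circ L^n|_l+|v\circ L^{-n}|_l$. By the chain rule and a change of variables, $|v\circ f^{\pm n}|_l$ differs from $|v\circ L^{\pm n}|_l$ by $o(|v|_l)$, uniformly in $v$. Here we use that $|v|_j\le C|v|_l$ for $1\le j\le l$. Therefore
\begin{equation}\label{escape}
(2^l-o(1))\,|v|_l\le|v\circ f^n|_l+|v\circ f^{-n}|_l.
\end{equation}

Equation \eqref{inv} for $f^{\pm n}$ gives
$$\sigma\circ f^{\pm n}=L_Q^{\pm n}\sigma L_P^{\mp n}+\Psi_\pm(\cdot,\sigma),$$
where $\Psi_\pm\to0$ in $C^\infty$ on $\T^d\times\{\|\sigma\|\le1\}$. Moser's composition inequality \cite{Mo} states that $|\Psi_\pm(\cdot,\sigma)|_l\le C_l\|\Psi_\pm\|_{C^l}(1+|\sigma|_l)$. Hence
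$$|\sigma\circ f^{\pm n}|_l\le b|\sigma|_l+o(1+|\sigma|_l),$$
with $b$ independent of $l$. If $2^l>2b$, then \eqref{escape} gives $|\sigma|_l\to0$. So $\sigma\to0$ in $C^\infty$.

\smallskip
\emph{Step 3: a change of coordinates.} Choose a Diophantine $\alpha\in P_0$. For $t\in P_0$, the vector field $Y_t=t+\sigma t$ is tangent to $P$. For $t$ in a small closed ball about $\alpha$, Theorem \ref{kam} gives $Y_t=(\Phi_t)_*\alpha+c(t)$. When $\sigma=0$ we have $c(t)=t-\alpha$, by comparing rotation vectors. Hence $c(t)\to t-\alpha$ uniformly. By Brouwer's theorem, there are parameters $t\to\alpha$ for which $c=c(t)$ lies in $Q_0$. For them, $\Phi=\Phi_t$ tends to the identity.

Replace $f$ by $\Phi^{-1}f\Phi$, and $P$ by its pull-back. We still have $f\to L$ and $\sigma\to0$ in $C^\infty$. Now $P$ contains the vector field $\alpha+(D\Phi)^{-1}c$, so $\sigma\alpha=c+o(|c|)$ in every $C^l$ norm. Taking means, we get $|c|\le C|\bar\sigma|$. Thus
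\begin{equation}\label{gauge}
\|\sigma\alpha\|_{C^l}\le C_l|\bar\sigma|.
\end{equation}

\smallskip
\emph{Step 4: vanishing of $\sigma$.} Put $\tilde\sigma=\sigma-\bar\sigma$ and $s=\|\tilde\sigma\|_{C^1}$. We show that $s=o(s)$.

Take the mean of \eqref{inv}. The mean of $Df$ is $L$, so the terms without $\tilde\sigma$ contribute exactly $L_Q\bar\sigma-\bar\sigma L_P$. The other terms contribute $o(s)$, because $Df\to L$, the mean of $\tilde\sigma$ is zero, and
$$\int\tilde\sigma\circ f=\int\tilde\sigma\,\big(|\det Df^{-1}|-1\big)=o(s).$$
Since $L_P$ and $L_Q$ have no common eigenvalue, we conclude that
\begin{equation}\label{mean}
|\bar\sigma|=o(s).
\end{equation}

Next consider the Levi form of $P$. Under the identifications $P\cong P_0$ and $T\T^d/P\cong Q_0$, it is
\begin{equation}\label{levi}
\Theta(t,t')=[Y_t,Y_{t'}]=(\partial_{t+\sigma t}\,\sigma)t'-(\partial_{t'+\sigma t'}\,\sigma)t.
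\end{equation}
Derivatives of $\sigma$ in constant directions have mean zero, so $|\bar\Theta|\le Cs^2$.

The tensor $\Theta$ is invariant under $f$. Hence $\Theta\circ f^{\pm n}$ is obtained from $\Theta$ by a linear map whose coefficients converge in $C^\infty$ to constants. This gives
$$|\Theta\circ f^{\pm n}|_l\le b'|\Theta|_l+o(|\Theta|_l+|\bar\Theta|),$$
with $b'$ independent of $l$. By \eqref{escape}, $|\Theta|_l=o(|\bar\Theta|)$ for large $l$. The Sobolev inequality now gives $\|\Theta\|_{C^l}=O(s^2)$ for each $l$.

Put $t=\alpha$ in \eqref{levi}:
$$(\partial_\alpha\sigma)t'=\Theta(\alpha,t')-(\partial_{\sigma\alpha}\sigma)t'+\partial_{t'+\sigma t'}(\sigma\alpha).$$
By \eqref{gauge} and \eqref{mean}, $\|\partial_\alpha\sigma\|_{C^l}=o(s)$ for each $l$. Since $\alpha$ is Diophantine, $s\le C\|\partial_\alpha\sigma\|_{C^l}$ for some fixed $l$. So $s=o(s)$, which means that eventually $s=0$. By \eqref{mean}, eventually $\sigma=0$.

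Thus $Df$ preserves $P_0$. Write $f=L+X$. The $Q_0$ component of $X$ is constant along $P_0$, and hence constant. As $L-\mathrm{Id}$ is invertible, conjugation by a translation removes it.
\end{proof}

\section{Maxima for Lyapunov Exponents and Entropy Rigidity}

We take $\U$ as in Proposition \ref{linear}, and shrink it so that the usual cone conditions hold and its elements are bunched by blocks.

\subsection{Proof of Theorem \ref{main}}
The following lemma is of a known type; compare \cite{MT,SY}.

\begin{lemma}\label{extremal}
Let $f\in\U$ be conservative, let $k$ be a gap, and put $E=E_k(f)$. Then $\Lambda_k(f)\le\Lambda_k(L)$. If equality holds, $\log J^E$ is cohomologous to a constant.
\end{lemma}

\begin{proof}
Let $\omega_E$ be a constant $k$-form with kernel $F_k(L)$, and $\omega_F$ a constant $(d-k)$-form with kernel $E_k(L)$. Write $(f^n)^*\omega_E\wedge\omega_F=a_n\,\omega_E\wedge\omega_F$. Since $f$ is homotopic to $L$, the Haar mean of $a_n$ is $\pm e^{n\Lambda_k(L)}$.

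The planes $Df^n(E_k(L))$ stay uniformly transverse to $F_k(L)$ and to $F_k(f)$. So $a_n$ never vanishes, and $|a_n|$ is uniformly comparable to $|\det Df^n|E|$. Let $S_n$ be the Birkhoff sums of the H\"older function $g=\log J^E-\Lambda_k(L)$. We have shown that $\int e^{S_n}dm\le C$.

Jensen's inequality gives $\Lambda_k(f)-\Lambda_k(L)=\int g\,dm\le0$. In case of equality, $\int|S_n|\,dm=2\int S_n^+\,dm\le2C$. If $g$ were not cohomologous to zero, $S_n/\sqrt n$ would converge in law to a nondegenerate Gaussian \cite{PP}. This is incompatible with the last bound.
\end{proof}

The lemma gives the inequality and (1)$\Rightarrow$(2). Assume (2). By Theorem \ref{flag}, one of $E_k(f),F_k(f)$ contains a nonzero smooth invariant subbundle, namely $V_1$. Proposition \ref{linear} then gives (3).

Assume (3). If $X$ takes values in $F_k(L)$, the derivative of $L+X$ acts as $L$ on $\R^d/F_k(L)$. So $\lambda_1(L),\dots,\lambda_k(L)$ are exponents of $f$, with multiplicity. They exceed the exponents along $F_k(f)$, so they are the $k$ largest ones. The other case is symmetric, and (4) follows. Finally, (4) implies (1) because the sum of all the exponents is zero. \qed

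\medskip
Corollary \ref{corubd} follows from the case $k=\dim E^u$, together with Lemmas \ref{ubd} and \ref{extremal}.

\subsection{Proof of Theorem \ref{symp}}
The stable and unstable bundles of a symplectic Anosov diffeomorphism are Lagrangian. By Theorem \ref{main}, $f$ is smoothly conjugate to a map $g=L+X$, where $X$ takes values in a proper invariant subspace $P_0$.

We first reduce to $P_0=E^u(L)$ or $E^s(L)$. One of $P_0+E^u(L)$ and $P_0+E^s(L)$ is proper. The two cases are symmetric, so suppose that $W=P_0+E^u(L)$ is. The derivative of $g$ preserves $W$ and contracts $\R^d/W$, so $E^u(g)\subset W$. The symplectic orthogonal of $W$ is therefore a nonzero smooth invariant subbundle of $E^u(g)$. Carry it back to $f$ and apply Proposition \ref{linear}. We find that $f$ is of type $U=E^u(L)$.

So we may assume that $g=L+X$, with $X$ taking values in $U$, and that $g$ preserves a smooth symplectic form $\omega$. Then $E^u(g)=U$, and $U$ is Lagrangian for $\omega$. Let $\omega_0$ be the mean of $\omega$, which is the constant form in its cohomology class. It is $L$-invariant and vanishes on $U$. It is nondegenerate because $\int\omega_0^{d/2}=\int\omega^{d/2}$. For every smooth $Y:\T^d\to U$ we have
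\begin{equation}\label{shear}
(\mathrm{id}+Y)^*\omega_0=\omega_0+d(i_Y\omega_0),
\end{equation}
since the term quadratic in $DY$ vanishes.

Write $\omega=\omega_0+d\eta$, where $\eta$ has mean zero. As $d\eta$ vanishes on $U$, the Fourier coefficients of $\eta$ satisfy $\hat\eta(\nu)|_U=b_\nu\,\nu|_U$ for some numbers $b_\nu$. By \eqref{liouville}, the $b_\nu$ decay faster than any power of $|\nu|$. Subtracting from $\eta$ the differential of a smooth function, we may therefore assume that $\eta|_U=0$. Then $\eta=i_Y\omega_0$ for a smooth $Y:\T^d\to U$.

By \eqref{shear}, the map $\Psi=\mathrm{id}+Y$ satisfies $\Psi^*\omega_0=\omega$. It is thus a local diffeomorphism homotopic to the identity, and hence a diffeomorphism. The map $\Psi g\Psi^{-1}$ preserves $\omega_0$ and has the form $L\circ(\mathrm{id}+Y')$, with $Y':\T^d\to U$. By \eqref{shear} again, $i_{Y'}\omega_0$ is closed. It also vanishes on $U$, so by Cartan's formula it is invariant under translations along $U$. These translations are dense, so $Y'$ is constant. Therefore $\Psi g\Psi^{-1}$ is affine, and a translation conjugates it to $L$. \qed

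\section{Appendix}

We prove the two facts about polynomials used in Section \ref{secsand}.

\begin{lemma}\label{interp}
Let $G\subset[-1,1]$ have $p$ points and let $n\ge1$. There are $C,\epsilon>0$ with the following property. Let $g$ be smooth on $[-5,5]^n$, with $|\partial_i^pg|\le\eta$ for every $i$. Suppose that, for each $a\in G^n$, we have $|g|\le\eta$ at some point within distance $\epsilon$ of $a$. Then $|g|\le C\eta$ on $[-5,5]^n$.
\end{lemma}

\begin{proof}
Let $I_i$ be Lagrange interpolation at $G$ in the $i$-th variable. It is bounded in the uniform norm, and $|g-I_ig|\le C\eta$. The polynomial $q=I_1\cdots I_ng$ satisfies
$$|g-q|\le\sum_i|I_1\cdots I_{i-1}(g-I_ig)|\le C\eta.$$
So $|q|\le C\eta$ at the given points. On polynomials of degree less than $p$ in each variable, evaluation at $G^n$ is invertible. It remains uniformly invertible when the points are moved slightly. Hence $|q|\le C\eta$ on the whole cube.
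\end{proof}

\begin{lemma}\label{rank}
There is $c>0$ such that every subspace $\mathcal S\subset\mathcal P$ with $\dim\mathcal S>(\rho-1)D^d$ contains unit vectors $\xi^1,\dots,\xi^\rho$ with $|\xi^1\wedge\dots\wedge\xi^\rho(z)|\ge c$ at some $z\in[-\frac12,\frac12]^d$.
\end{lemma}

\begin{proof}
The maximum of this quantity depends continuously on $\mathcal S$. By compactness of the Grassmannians, it suffices to show that it is positive. Let $q$ be the largest dimension of $\{\xi(z):\xi\in\mathcal S\}$ for $z$ in the cube. Some linear map $\R^N\to\R^q$ is injective on these spaces for all $z$ in a nonempty open set. A polynomial which vanishes on an open set is zero, so composition with this map is injective on $\mathcal S$. Thus $\dim\mathcal S\le qD^d$, and $q\ge\rho$.
\end{proof}

\begin{thebibliography}{MMRU}

\bibitem[BB]{BB} A. Baraviera and C. Bonatti, \emph{Removing zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 23 (2003).

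\bibitem[BKR]{BKR} J. Bochi, A. Katok and F. Rodriguez Hertz, \emph{Flexibility of Lyapunov exponents}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[BSYY]{BSYY} J. Buzzi, Y. Shi, F. Yang and J. Yang, \emph{Margulis measures on expanding foliations: construction and rigidity}, arXiv:2607.13556.

\bibitem[C]{C} C. Chevalley, \emph{Th\'eorie des groupes de Lie, Tome III}, Hermann, 1955.

\bibitem[dlL]{dlL} R. de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992).

\bibitem[Fl]{Fl} L. Flaminio, \emph{Local entropy rigidity for hyperbolic manifolds}, Comm. Anal. Geom. 3 (1995).

\bibitem[GKS]{GKS} A. Gogolev, B. Kalinin and V. Sadovskaya, \emph{Local rigidity of Lyapunov spectrum for toral automorphisms}, Israel J. Math. 238 (2020).

\bibitem[GR]{GR} A. Gogolev and F. Rodriguez Hertz, \emph{Symplecto-rigidity and bootstrap for Anosov symplectomorphisms and contact Anosov flows}, arXiv:2609.10769.

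\bibitem[Ha]{Ha} R. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[Hu]{Hu} T. Humbert, \emph{Katok's entropy conjecture near real and complex hyperbolic metrics}, arXiv preprint, 2024.

\bibitem[J]{J} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[KS]{KS} B. Kalinin and V. Sadovskaya, \emph{Cocycles with one exponent over partially hyperbolic systems}, Geom. Dedicata 167 (2013).

\bibitem[KSW]{KSW} B. Kalinin, V. Sadovskaya and Z. J. Wang, \emph{Global smooth rigidity for toral automorphisms}, arXiv:2407.13877.

\bibitem[MMRU]{MMRU} F. Micena, R. Moore, J. Rodriguez Hertz and R. Ures, \emph{Measures of maximal entropy that are SRB}, arXiv:2404.05645.

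\bibitem[MT]{MT} F. Micena and A. Tahzibi, \emph{Regularity of foliations and Lyapunov exponents of partially hyperbolic dynamics on 3-torus}, Nonlinearity 26 (2013).

\bibitem[Mo]{Mo} J. Moser, \emph{A rapidly convergent iteration method and non-linear differential equations, I and II}, Ann. Scuola Norm. Sup. Pisa 20 (1966).

\bibitem[O]{O} OpenAI, \emph{Entropy equality and local symmetry in negative curvature}, preprint, 2026, github.com/openai/math.

\bibitem[PP]{PP} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).

\bibitem[S]{S} V. Sadovskaya, \emph{Cohomology of fiber bunched cocycles over hyperbolic systems}, Ergodic Theory Dynam. Systems 35 (2015).

\bibitem[SY]{SY} R. Saghin and J. Yang, \emph{Lyapunov exponents and rigidity of Anosov automorphisms and skew products}, Adv. Math. 355 (2019).

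\bibitem[W]{W} Z. J. Wang, \emph{Global periodic-data rigidity for irreducible toral automorphisms}, arXiv:2606.29603.

\end{thebibliography}

\end{document}
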